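\documentclass[11pt,leqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\eps{\varepsilon}
\newcommand\cR{\mathcal R}
\newcommand\cZ{\mathcal Z}
\newcommand\cN{\mathcal N}
\newcommand\cE{\mathcal E}
\newcommand\one{\mathbf 1}
\newcommand\ve{\mathbf e}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Global stability of smooth hydraulic shock profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By means of a one-sided comparison principle, we show that every smooth hydraulic shock profile of the inviscid Saint-Venant equations attracts all entropy solutions whose data approach its endstates exponentially. No smallness is assumed of either the wave or the perturbation, and the solution may contain shocks and dry regions. Convergence is exponential in $L^1$, toward the translate determined by conservation of mass. In particular, this determines the large-time behavior of the dam-break problem whenever the associated profile is smooth. To our knowledge it is the first global stability theorem for large-amplitude shock profiles of a quasilinear relaxation system.
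\end{abstract}

\maketitle

\section{Introduction}

In this paper, continuing the study begun in \cite{YZ,SYZ}, we consider large perturbations of hydraulic shocks of the Saint-Venant equations
\be\label{sv}
\begin{aligned}
\partial_t h+\partial_x(hu)&=0,\\
\partial_t(hu)+\partial_x\Big(hu^2+\frac{h^2}{2F^2}\Big)&=h-u|u|.
\end{aligned}
\ee
Here $h\ge0$ is the depth of a layer of fluid running down an incline, $u$ is its velocity, and $F>0$ is the Froude number. The source is gravity minus Ch\'ezy friction. It vanishes when $u=\sqrt h$, so \eqref{sv} is a $2\times2$ relaxation system \cite{W,L} with equilibrium law $\partial_th+\partial_xh^{3/2}=0$. We assume throughout that $0<F<2$, which is Jeffreys' condition for stability of uniform flow \cite{Je}.

Fix $H_L>H_R>0$, and set $U_L=\sqrt{H_L}$, $U_R=\sqrt{H_R}$. A \emph{hydraulic shock profile} is a traveling wave
\be\label{prof}
(h,u)=(H,U)(x-ct),\qquad (H,U)(-\infty)=(H_L,U_L),\quad (H,U)(+\infty)=(H_R,U_R).
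\ee
Its speed is that of the equilibrium shock, $c=(H_L^{3/2}-H_R^{3/2})/(H_L-H_R)$.

\begin{proposition}[\cite{YZ}]\label{existprop}
For $0<F<2$ and $H_L>H_R>0$ there is a profile \eqref{prof}. If
\be\label{smooth}
F<\sqrt{H_R/H_L}+H_R/H_L,
\ee
then it is smooth, $H'<0$, and it converges to its endstates exponentially, together with its derivatives. If equality holds in \eqref{smooth} the profile has a corner, and if the reverse inequality holds it contains a subshock.
\end{proposition}

The smooth profiles are the monoclinal flood waves of hydraulics \cite{LW,W}. They need not be weak: at $F=1/5$, condition \eqref{smooth} allows depth ratios up to $34$, and the admissible ratio tends to infinity as $F\to0$.

Sukhtayev, Yang and Zumbrun \cite{SYZ} proved that all profiles other than the one with a corner are spectrally stable. By \cite{MZ,MZ2,YZ}, they are therefore stable under perturbations that are small in $L^1\cap H^2$. Faye, Rodrigues, Yang and Zumbrun \cite{FRYZ} obtained exponential convergence for small perturbations in exponentially weighted spaces. These results are local, and concern solutions in which no new shocks form. Numerical experiments \cite{YZ,FRYZ} suggest that much more is true: solutions starting from dam-break data, or from large perturbations of such data, also settle onto a hydraulic shock. We prove this for all smooth profiles.

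\subsection{Main results}
Large solutions of \eqref{sv} develop shocks, and no positive lower bound for their depth is known. We therefore work with entropy solutions, using the weak entropies of \cite{LPT}. Let $a=\sqrt h/F$ be the sound speed, and let $dm(\zeta)=\frac2\pi\sqrt{1-\zeta^2}\,d\zeta$ on $[-1,1]$. For $\psi\in C^2(\R)$ put
\be\label{entropies}
\begin{gathered}
\eta_\psi=h\int\psi(u+2a\zeta)\,dm,\qquad
\Phi_\psi=h\int(u+a\zeta)\,\psi(u+2a\zeta)\,dm,\\
G_\psi=(h-u|u|)\int\psi'(u+2a\zeta)\,dm .
\end{gathered}
\ee

\begin{definition}\label{def}
An \emph{entropy solution} with data $(h_0,u_0)$ is a pair $(h,u)$, with $h\ge0$ and bounded on $\R\times[0,T]$ for each $T$, such that
\be\label{entropy}
\iint\big(\eta_\psi\varphi_t+\Phi_\psi\varphi_x+G_\psi\varphi\big)\,dx\,dt+\int\eta_\psi(h_0,u_0)\varphi(x,0)\,dx\ge0
\ee
for every convex $\psi\in C^2$ and every Lipschitz $\varphi\geq0$ with compact support in $\R\times[0,\infty)$. On the dry set $\{h=0\}$, where the velocity is undetermined, we allow $G_\psi=-\int\psi'(\xi)\xi|\xi|\,d\nu_{x,t}(\xi)$ for any measurable family of probability measures $\nu_{x,t}$ with uniformly bounded support.
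\end{definition}

Affine $\psi$ give \eqref{sv}, and $\psi=\xi^2/2$ gives the energy inequality. The usual convention of no friction on dry ground is the case $\nu_{x,t}=\delta_0$; allowing other measures only enlarges the class of solutions. Entropy solutions exist for all bounded data (Appendix \ref{s:exist}). They are not known to be unique, and our result applies to each of them.

We consider bounded measurable data, $h_0\ge0$, such that for some $C,\kappa_0>0$
\be\label{data}
\begin{aligned}
|h_0-H_L|+|u_0-U_L|&\le Ce^{\kappa_0x} &&\text{for }x<0,\\
|h_0-H_R|+|u_0-U_R|&\le Ce^{-\kappa_0x} &&\text{for }x>0 .
\end{aligned}
\ee
The constant $C$ is arbitrary. On any bounded interval the data may thus have large jumps, reversed flow, or dry patches.

\begin{theorem}\label{main}
Let $(H,U)$ be any smooth hydraulic shock profile, that is, assume \eqref{smooth}. Let $(h,u)$ be any entropy solution whose data satisfy \eqref{data}, and set
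\[
x_\infty=\frac1{H_L-H_R}\int_\R(h_0-H)\,dx .
\]
Then there are $C,\vartheta>0$, depending on the solution, such that for $t\geq 0$
\be\label{mainest}
\big\|(h,hu)(\cdot,t)-(H,HU)(\cdot-ct-x_\infty)\big\|_{L^1(\R)}\le Ce^{-\vartheta t}.
\ee
Moreover, $h(x,t)\le H(x-ct-x_\infty)+Ce^{-\vartheta t}$ almost everywhere.
\end{theorem}

\begin{proof}
This follows from Propositions \ref{trap} and \ref{decay} below; see Section \ref{s:end}.
\end{proof}

The solution is also uniformly bounded, so the convergence is exponential in $L^p$ for every $p<\infty$. Two special cases are worth recording.

\begin{corollary}\label{maincor}
Assume \eqref{smooth}.
\begin{enumerate}
\item[(i)] Every entropy solution of the dam-break problem, with data $(H_L,U_L)$ for $x<0$ and $(H_R,U_R)$ for $x>0$, converges exponentially in $L^1$ to a hydraulic shock. The same holds after any bounded modification of the data on a bounded interval that keeps $h_0\geq0$.
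\item[(ii)] The translates of the profile are the only entropy solutions satisfying \eqref{data} that are time-periodic in the frame moving with speed $c$.
\end{enumerate}
\end{corollary}

\subsection{Discussion and open problems}
Global stability of shock profiles is well understood for scalar viscous conservation laws \cite{IO,FS}, and for semilinear $2\times2$ relaxation systems such as that of Jin and Xin \cite{Na,MN,Se}. In both cases the flow preserves order and contracts $L^1$. For viscous systems there are large-perturbation results for weak shocks, for example \cite{KV}. For a genuinely nonlinear hyperbolic system such as \eqref{sv}, neither order preservation nor $L^1$ contraction is available.

Our starting point is that half of a comparison principle survives. Write $W=(u+2a,\,2a-u)$ for the Riemann invariants. We show in Corollary \ref{compcor} that
\begin{center}
\emph{if $W$ lies below a smooth hydraulic shock profile initially, then it does so for all time.}
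\end{center}
Here $W$ is an arbitrary entropy solution. The reason is that the coupling between the two invariants has a favorable sign under a condition involving only the gradient of the upper function, and every smooth profile satisfies this condition. There is no corresponding bound from below, because shocks lower one of the invariants.

Conservation of mass replaces the missing lower bound. Once the solution lies below a translate of the profile, the difference in depth is a nonnegative density of finite mass, which we call the \emph{deficit}. We prove that the deficit cannot escape to infinity, and that a deficit near the front forces a pointwise gap between the solution and the translate above it. The translate can then be moved backward, and iteration gives Theorem \ref{main}. No spectral information is used.

Several of the tools have precedents. Invariant regions go back to \cite{CCS}, and their derivation from the entropies \eqref{entropies} to \cite{LPT}. Tsuge has used invariant regions for gas dynamics that depend on position \cite{Ts1} and on integrals of the solution \cite{Ts2}. Supersolutions with a moving phase are due to Fife and McLeod \cite{FM}, and our final iteration is a one-sided version of the squeezing method of Chen \cite{Ch}.

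The theorem does not cover profiles with a corner or a subshock. The invariant $2a-u$ jumps upward across a subshock, so such a profile is not monotone in $W$, and our comparison argument does not apply to it. Global stability in that range remains open. It would also be interesting to replace \eqref{data} by mere integrability, and to decide whether the convergence is uniform in $x$, which would require a lower bound on the depth.

\section{Profiles and reduction to Riemann invariants}

\subsection{Riemann invariants}
Set
\[
R=u+2a,\qquad Z=2a-u,\qquad W=(R,Z),\qquad \lambda_\pm=u\pm a,\qquad S(h,u)=1-\frac{u|u|}h .
\]
Smooth solutions with $h>0$ satisfy
\be\label{diag}
R_t+\lambda_+R_x=S,\qquad Z_t+\lambda_-Z_x=-S .
\ee
The equilibrium of depth $h$ is $W_*(h)=(2+F,2-F)\sqrt h/F$. Since $F<2$, both of its components are positive and increase with $h$.

For a pair of functions $B=(\cR,\cZ)$, the notation $W\le B$ means that $R\le\cR$ and $Z\le\cZ$ almost everywhere on the wet set $\{h>0\}$. Sets such as $\{R>\cR\}$ are understood as subsets of the wet set. We write $\one=(1,1)$.

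Let $\cR>\cZ>0$. The states below $B$ fill a triangle in the $(a,u)$-plane, with apex
\[
a_B=\tfrac14(\cR+\cZ),\qquad u_B=\tfrac12(\cR-\cZ)>0 .
\]
A subscript $B$ denotes evaluation at the apex. The first lemma bounds the source on the two sides of the triangle that meet there.

\begin{lemma}\label{faces}
Let $0<a\le a_B$, $h=F^2a^2$, and $\delta=a_B-a$. Then
\[
S(h,\cR-2a)\le S_B-g_+\delta,\qquad -S(h,2a-\cZ)\le-S_B-g_-\delta,
\]
where
\be\label{g}
g_+=\frac{2u_B\cR}{h_Ba_B},\qquad g_-=\frac{u_B\cZ}{2h_Ba_B}.
\ee
\end{lemma}

\begin{proof}
For $0<a\le\cR/2$ we have
\be\label{concave}
S(F^2a^2,\cR-2a)=1-F^{-2}(\cR/a-2)^2 .
\ee
This is concave in $a$, with derivative $g_+$ at $a_B$, which gives the first inequality.

For the second, $-S=F^{-2}y|y|-1$ with $y=2-\cZ/a$. Put $y_B=u_B/a_B>0$. Then $y_B-y\ge\cZ\delta/a_B^2$, and $y_B^2-y|y|\ge\frac12y_B(y_B-y)$ for all $y\le y_B$.
\end{proof}

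\subsection{Profiles}
Let $A=\sqrt H/F$. Bars denote other quantities evaluated along the profile, so that $\bar W=(\bar R,\bar Z)=(U+2A,2A-U)$. Convexity of $h^{3/2}$ gives the Lax inequalities
\be\label{lax}
\tfrac32U_R<c<\tfrac32U_L .
\ee
We fix $\kappa_1>0$ such that $\bar W'$, and the distance of $\bar W$ from the nearer endstate, are $O(e^{-\kappa_1|x|})$.

\begin{lemma}\label{proflem}
Assume \eqref{smooth}, and set $2b=A_R-(c-U_R)$. Then $b>0$, and along the profile
\[
\bar\lambda_+-c\ge2b,\qquad \bar\lambda_--c\le-2b,\qquad \bar R'<0,\qquad\bar Z'<0,\qquad \bar R>\bar Z\geq(2-F)A_R .
\]
Moreover, with $g_+$ evaluated at $B=\bar W$,
\be\label{key}
g_++\bar R'\ge 2U/H .
\ee
\end{lemma}

\begin{proof}
Since $c-U_R=H_L/(U_L+U_R)$, condition \eqref{smooth} says exactly that $b>0$. The mass equation gives $c-U=(c-U_R)H_R/H$, which lies in $(0,A_R-2b]$. This gives the bounds on $\bar\lambda_\pm$, and also $U\geq U_R$.

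The point $(H,HU)$ lies on a chord of the graph of $h^{3/2}$. Hence $U>\sqrt H$ and $\bar S<0$. By \eqref{diag},
\[
(\bar\lambda_+-c)\bar R'=\bar S,\qquad (\bar\lambda_--c)\bar Z'=-\bar S .
\]
Both invariants therefore decrease, and $\bar Z\ge\bar Z(+\infty)=(2-F)A_R$.

Finally,
\[
U-\sqrt H\le U-U_R=(c-U_R)\Big(1-\frac{H_R}H\Big)\le A\Big(1-\frac{H_R}H\Big)\le A-(c-U)=\bar\lambda_+-c .
\]
Thus $|\bar R'|=(U^2-H)/(H(\bar\lambda_+-c))\le2U/H$. On the other hand $g_+=2U\bar R/(HA)\ge4U/H$.
\end{proof}

\section{A one-sided comparison principle}\label{s:comp}

Call a time $t_0$ \emph{regular} if $t_0=0$, or if $t_0$ is a Lebesgue point of $t\mapsto(h,hu)(t)\in L^1_{loc}$. Almost every time is regular. At a regular time the solution may be restarted as an entropy solution, and any bound $W\le B$ with $B$ continuous that holds almost everywhere in space-time also holds at that time. All initial times below are chosen regular.

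Given $B=(\cR,\cZ)$, write $\cE=(R-\cR)_++(Z-\cZ)_+$.

\begin{lemma}\label{comp}
Let $(h,u)$ be an entropy solution. Let $\cR,\cZ$ be bounded Lipschitz functions on $\R\times[t_0,t_1]$, bounded below by a positive constant. Suppose that for some $C$, almost everywhere,
\begin{align}
S(h,\cR-2a)-\cR_t-\lambda_+\cR_x&\le C\cE\qquad\text{on }\{R>\cR\},\label{condR}\\
-S(h,2a-\cZ)-\cZ_t-\lambda_-\cZ_x&\le C\cE\qquad\text{on }\{Z>\cZ\}.\label{condZ}
\end{align}
If $W\le B$ at $t=t_0$, then $W\le B$ on $[t_0,t_1]$.
\end{lemma}

The functions $\cR$ and $\cZ$ are allowed to depend on the solution. This will be important in Section \ref{s:conv}.

\begin{proof}
Define
\[
N_+=h\int(u+2a\zeta-\cR)_+^3\,dm,\qquad N_-=h\int(-u-2a\zeta-\cZ)_+^3\,dm .
\]
Apply \eqref{entropy} with $\psi(\xi)=(\xi-\rho)_+^3$ and the test function $\varphi(x,t)\chi(\rho-\cR(x,t))$, where $\chi\geq0$ is a mollifier. Integrate in $\rho$, integrate by parts in $\rho$, and let $\chi$ tend to a Dirac mass. The source on the dry set is nonpositive, because $\rho>0$. We obtain
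\be\label{Nplus}
\partial_tN_++\partial_x\Phi_+\le3h\int(u+2a\zeta-\cR)_+^2\,\big[S(h,u)-\cR_t-(u+a\zeta)\cR_x\big]\,dm,
\ee
with $|\Phi_+|\le CN_+$, where the right side is zero on the dry set.

On the support of the integrand, $0\le\lambda_+-(u+a\zeta)\le\frac12(R-\cR)$. Also $S(h,u)\le S(h,\cR-2a)$ there, since $S$ decreases in $u$. By \eqref{condR}, the bracket in \eqref{Nplus} is at most $C\cE$.

For $k=2,3$ and $\ell\geq0$ we have
\[
I_k(\ell):=\int\big(\ell-2a(1-\zeta)\big)_+^k\,dm\asymp \ell^k\min(1,\ell/a)^{3/2},
\]
with absolute constants. Let $\ell_+=(R-\cR)_+$ and $\ell_-=(Z-\cZ)_+$, so that $N_\pm=hI_3(\ell_\pm)$. The right side of \eqref{Nplus} is at most
\[
ChI_2(\ell_+)(\ell_++\ell_-)\le ChI_3\big(\max(\ell_+,\ell_-)\big)\le C(N_++N_-).
\]
The same argument with $\psi(\xi)=(-\xi-\rho)_+^3$ and \eqref{condZ} applies to $N_-$. Gronwall's inequality for $\int e^{-|x|}(N_++N_-)\,dx$ now gives $N_\pm=0$.
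\end{proof}

To verify the hypotheses, introduce the residuals of \eqref{diag},
\[
\cN_+[B]=\cR_t+\lambda_{+,B}\cR_x-S_B,\qquad \cN_-[B]=\cZ_t+\lambda_{-,B}\cZ_x+S_B .
\]

\begin{lemma}\label{test}
Let $B$ be Lipschitz, with values in a compact subset of $\{\cR>\cZ>0\}$, and put $\delta=(a_B-a)_+$. Then \eqref{condR} and \eqref{condZ} follow respectively from
\begin{align}
\cN_+[B]+(g_++\cR_x)\,\delta&\ge-C\cE\qquad\text{on }\{R>\cR\},\label{testR}\\
\cN_-[B]+(g_--\cZ_x)\,\delta&\ge-C\cE\qquad\text{on }\{Z>\cZ\}.\label{testZ}
\end{align}
\end{lemma}

\begin{proof}
We have $4(a-a_B)\le\cE$. Hence $\lambda_+=\lambda_{+,B}+\delta+O(\cE)$ on $\{R>\cR\}$, and $\lambda_-=\lambda_{-,B}-\delta+O(\cE)$ on $\{Z>\cZ\}$. If $a\le a_B$, apply Lemma \ref{faces}. If $a>a_B$, then $S(h,\cR-2a)$ and $S(h,2a-\cZ)$ both equal $S_B+O(\cE)$.
\end{proof}

We call $B$ a \emph{supersolution} if it is as in Lemma \ref{test} and, almost everywhere,
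\be\label{super}
\cN_\pm[B]\ge0,\qquad g_++\cR_x\ge0,\qquad g_--\cZ_x\ge0 .
\ee
Equilibria are supersolutions. By Lemma \ref{proflem}, so are smooth profiles.

\begin{corollary}\label{compcor}
If an entropy solution lies below a supersolution at a regular time, it does so at all later times. This applies in particular to $W_*(H_0)$ for any $H_0>0$, and to $\bar W(x-ct-\sigma)$ for any smooth profile and any $\sigma\in\R$.
\end{corollary}

\section{Trapping of large solutions}\label{s:trap}

From now on $(h,u)$ is an entropy solution with data satisfying \eqref{data}. In this section we show that it eventually lies below a slightly perturbed translate of the profile.

\subsection{Barriers}

\begin{lemma}\label{apriori}
There is $H_m$ such that $W\le W_*(H_m)$ for all $t\geq0$. For each $T$ there is $C_T$ such that, for $t\le T$,
\[
W\le W_*(H_L)+C_Te^{\kappa_0x}\one,\qquad W\le W_*(H_R)+C_Te^{-\kappa_0x}\one .
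\]
\end{lemma}

\begin{proof}
The first claim follows from Corollary \ref{compcor}. For the second, take
\[
B=(2+F,2-F)\,(A_L+f),\qquad f=M\min(e^{\kappa_0x+\Lambda t},1),
\]
with $M$ so large that $W\le B$ initially. Then $S_B=0$. Where $f=M$ the function $B$ is constant. Elsewhere $\cN_\pm[B]\ge(2-F)(\Lambda-C)f$ and $|B_x|\delta\le Cf$, with $C$ independent of $\Lambda$. So Lemma \ref{test} applies for large $\Lambda$. The bound on the right is proved in the same way.
\end{proof}

\begin{lemma}\label{modes}
Let $H_0>0$ and $c_*\neq\frac32\sqrt{H_0}$. Let $\kappa\neq0$ be sufficiently small and have the sign of $\frac32\sqrt{H_0}-c_*$.
\begin{enumerate}
\item[(i)] There is a vector $\ve=\ve(H_0,c_*,\kappa)$ with positive entries such that the linearization of $(\cN_+,\cN_-)$ at $W_*(H_0)$ maps $e^{\kappa(x-c_*t)}\ve$ to $e^{\kappa(x-c_*t)}$ times a vector with positive entries.
\item[(ii)] There is $\delta_0>0$ with the following property. Suppose that $W\le W_*(H_0+\delta_0)$ at time $t_0$, that $|H_1-H_0|\le\delta_0$, and that $M>0$. If the bound
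\[
W\le W_*(H_1)+Me^{\kappa(x-c_*t)}\ve
\]
holds at $t_0$, then it holds for all $t\ge t_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $U_0=\sqrt{H_0}=FA_0$. At $W_*(H_0)$, the partial derivatives of $S$ with respect to $R$ and $Z$ are $-(2-F)/(2U_0)$ and $(2+F)/(2U_0)$. Put $k_\pm=(2\pm F)(U_0\pm A_0-c_*)$, so that $k_++k_-=4(\frac32U_0-c_*)$. Take $\ve=(2+F+\kappa p_0,\,2-F)$, with $p_0$ chosen so that $\nabla S\cdot\ve=\frac\kappa2(k_+-k_-)$. Both linearized residuals then equal $\frac\kappa2(k_++k_-)+O(\kappa^2)$ times the exponential. This proves (i).

For (ii), let $B=W_*(H_1)+\min(Me^{\kappa(x-c_*t)},\delta_1)\ve$. By (i) and continuity, \eqref{super} holds if $\delta_0$ and $\delta_1$ are small. Decrease $\delta_0$ so that $W_*(H_0-\delta_0)+\delta_1\ve\geq W_*(H_0+\delta_0)$. Then $W\le B$ at $t_0$, and Corollary \ref{compcor} applies.
\end{proof}

Now assume \eqref{smooth}. For small $\kappa\in(0,\kappa_1)$, choose a smooth function $\omega$ with values in $(0,\infty)^2$ such that
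\[
\omega(x)=e^{\kappa x}\ve(H_L,c,\kappa)\quad(x\le-1),\qquad\omega(x)=e^{-\kappa x}\ve(H_R,c,-\kappa)\quad(x\ge1).
\]
This is possible by \eqref{lax}. Following \cite{FM}, define
\be\label{Bse}
B_{\sigma,\eps}(x,t)=\big(\bar W+\eps e^{-\theta t}\omega\big)\big(x-ct-X(t)\big),\qquad X(t)=\sigma+K\eps(1-e^{-\theta t}).
\ee

\begin{lemma}\label{FMlem}
There is $\theta>0$ such that the following holds for every sufficiently large $K$. There are $\eps_0,g_0>0$ such that $B_{\sigma,\eps}$ is a supersolution for all $\sigma\in\R$ and $0\le\eps\le\eps_0$, and
\be\label{margin}
g_++\cR_x\ge g_0,\qquad g_--\cZ_x\ge g_0,\qquad \pm(\lambda_{\pm,B}-c)\ge\tfrac32b .
\ee
\end{lemma}

\begin{proof}
For small $\eps_0$, \eqref{margin} follows from Lemma \ref{proflem}. Let $\mathcal L$ be the linearization of $(\cN_+,\cN_-)$ about the profile, acting on functions of $x-ct$. By Lemma \ref{modes}(i), there are $\theta,L>0$ such that $\mathcal L\omega\ge3\theta\omega$ outside $[-L,L]$. Since $|\omega'|\le C\omega$ componentwise, expansion gives
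\[
(\cN_+,\cN_-)[B_{\sigma,\eps}]\ge\eps e^{-\theta t}\big(-K\theta\bar W'+\mathcal L\omega-\theta\omega-C_K\eps\,\omega\big).
\]
Both components of $-\bar W'$ are positive. The right side is therefore nonnegative on $[-L,L]$ if $K$ is large and $\eps_0$ is small, and outside $[-L,L]$ if $C_K\eps_0\le\theta$.
\end{proof}

\subsection{Decay of large overshoots}
The next step holds for all $F<2$, with or without \eqref{smooth}.

\begin{proposition}\label{overshoot}
For every $H_0>H_L$, we have $W\le W_*(H_0)$ for all sufficiently large $t$.
\end{proposition}

\begin{proof}
Let $H_\infty$ be the infimum of those $H_0>H_L$ for which the conclusion holds. It is finite by Lemma \ref{apriori}. Suppose that $H_\infty>H_L$.

Since $F<2$, we can choose $H_2\in(H_L,H_\infty)$ so close to $H_\infty$ that the pair $(H_\infty,H_2)$ satisfies \eqref{smooth}. Choose $c_*$ strictly between the shock speed of this pair and $\frac32\sqrt{H_\infty}$. Let $\kappa>0$, $\ve$ and $\delta_0$ be given by Lemma \ref{modes} for $H_\infty$ and $c_*$. Finally choose
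\[
\max(H_2,H_\infty-\delta_0)<H_1<H_\infty<H_3<H_\infty+\delta_0,
\]
with $H_3$ so close to $H_\infty$ that $(H_3,H_2)$ has a smooth profile $\tilde W$, of speed $\tilde c<c_*$.

At some time $t_0$ we have $W\le W_*(H_4)$ for some $H_4<H_3$. By Lemma \ref{apriori}, at that time $W\le W_*(H_2)$ for large $|x|$. Hence, for sufficiently large $\sigma$ and $M$, the bounds
\[
W\le\tilde W(x-\tilde ct-\sigma),\qquad W\le W_*(H_1)+Me^{\kappa(x-c_*t)}\ve
\]
hold at $t_0$. They persist by Corollary \ref{compcor} and Lemma \ref{modes}(ii).

Use the first bound for $x\ge\frac12(\tilde c+c_*)t$ and the second for smaller $x$. This gives $W\le W_*(H_1)+o(1)\one$ uniformly in $x$ as $t\to\infty$, contradicting $H_1<H_\infty$.
\end{proof}

\begin{proposition}\label{trap}
Assume \eqref{smooth}. Let $\kappa$ be sufficiently small, and let $\eps_0$ be any positive number. Then there are a regular time $t$ and $\sigma\in\R$ such that
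\[
W(\cdot,t)\le(\bar W+\eps_0\omega)(\cdot-\sigma).
\]
\end{proposition}

\begin{proof}
Fix $c_*\in(c,\frac32U_L)$. Apply Lemma \ref{modes} to $H_L$ and $c_*$, with an exponent $\kappa_2\in(0,\kappa_0]$, obtaining $\delta_0$. Choose $\tilde H\in(H_L,H_L+\delta_0)$ such that $(\tilde H,H_R)$ has a smooth profile, of speed $\tilde c<c_*$. Let $\tilde B_{\sigma,\eps}$ be the supersolutions \eqref{Bse} built on this profile, with an exponent $\kappa_3\le\kappa_0$.

By Proposition \ref{overshoot}, at some time $t_0$ we have $W\le W_*(H_0)$ for some $H_0<\tilde H$. Together with the right tail bound in Lemma \ref{apriori}, this shows that $W(\cdot,t_0)\le\tilde B_{\sigma,\eps}(\cdot,0)$ for any fixed admissible $\eps>0$, provided $\sigma$ is large. The left tail bound allows us to apply Lemma \ref{modes}(ii) with $H_1=H_L$. Thus, for all $t\ge t_0$,
\be\label{twobounds}
W\le W_*(H_L)+Ce^{\kappa_2(x-c_*t)}\one,\qquad W\le W_*(H_R)+Ce^{-\kappa_3(x-\tilde ct)}\one .
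\ee

Let $\kappa<\min(\kappa_1,\kappa_2,\kappa_3)$. There are $L,c_0>0$ such that
\[
\bar W+\eps_0\omega\ge W_*(H_L)+c_0e^{\kappa x}\one\ \ \text{for }x\le-L,\qquad
\bar W+\eps_0\omega\ge W_*(H_R)+c_0e^{-\kappa x}\one\ \ \text{for }x\ge-L .
\]
Take $\sigma=\frac12(\tilde c+c_*)t$. For large $t$, the first bound in \eqref{twobounds} gives the claim for $x\le\sigma-L$, and the second gives it for $x\ge\sigma-L$.
\end{proof}

\section{Convergence to the profile}\label{s:conv}

Assume \eqref{smooth}. We pass to the frame moving with speed $c$, and translate so that $x_\infty=0$. From now on $\lambda_\pm$ stands for $u\pm a-c$. Constants may depend on the solution, but not on time unless this is indicated.

\subsection{The mass potential}
Put $\varrho=|h-H|+|u-U|$ on the wet set and $\varrho=H$ on the dry set. For bounded $f\ge0$,
\be\label{cone}
W\le\bar W+f\one\qquad\Longrightarrow\qquad \varrho\le C(H-h)+Cf .
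\ee
Indeed, the hypothesis gives $a\le A+f/2$ and $|u-U|\le2(A-a)+f$ on the wet set. Thus a one-sided bound makes the deficit control the whole perturbation.

The mass equation reads
\[
(H-h)_t=j_x,\qquad j:=h(u-c)-H(U-c)=O(\varrho).
\]
Fix $0<\kappa'<\min(\kappa_0,\kappa_1)$, and test this equation with $\chi_N=\exp\big(\kappa'\min(|x|,2N-|x|)\big)$. By Lemma \ref{apriori} and \eqref{cone}, for $t\le T$,
\[
\frac d{dt}\int\chi_N(H-h)\,dx\le C\int\chi_N(H-h)\,dx+C_T .
\]
Gronwall's inequality, \eqref{cone} and the limit $N\to\infty$ show that $\int e^{\kappa'|x|}\varrho\,dx$ is bounded on bounded time intervals. In particular $\int(H-h)\,dx=0$ for all $t$. The Lipschitz function
\be\label{w}
w(x,t)=\int_{-\infty}^x(H-h)\,dy\qquad\text{satisfies}\qquad w_x=H-h,\quad w_t=j,
\ee
and is $O(e^{-\kappa'|x|})$ on bounded time intervals.

Fix $\kappa$ as in Proposition \ref{trap}. If $W\le(\bar W+\eps\omega)(\cdot-\sigma)$ with $\eps\le1$, then conservation of mass gives $\sigma\ge-C_0\eps$, where $C_0$ depends only on the profile and $\omega$. Fix $K\ge2C_0$ and $\eps_0\leq1$ as in Lemma \ref{FMlem}. Move the origin of time to the time given by Proposition \ref{trap}. For regular $t\ge0$, define
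\[
s(t)=\min\big\{\sigma+K\eps:\ 0\le\eps\le\eps_0,\ \ W(\cdot,t)\le(\bar W+\eps\omega)(\cdot-\sigma)\big\}.
\]
Every admissible pair satisfies $|\sigma|+\eps\le C(\sigma+K\eps)$, so the minimum is attained and is nonnegative. In \eqref{Bse} the quantity $X(t)+K\eps e^{-\theta t}$ is constant. Hence $s$ is nonincreasing. We extend it to all $t\geq0$ by taking the infimum over earlier regular times, and put $s_0=s(0)$.

From the definition, \eqref{cone} and $\int w_x\,dx=0$, we obtain
\be\label{size}
W\le\bar W+Cs(t)e^{-\kappa|x|}\one,\qquad \varrho\le Cw_x+Cs(t)e^{-\kappa|x|},\qquad \|\varrho\|_{L^1}+\|w\|_{L^\infty}\le Cs(t).
\ee
It remains to prove that $s$ decays exponentially. We may assume that $s_0>0$.

\subsection{Confinement of the deficit}

\begin{lemma}\label{tails}
There are $\mu,\vartheta_0,C_*>0$ with the following property. If $0<\vartheta\le\vartheta_0$ and $s(t)\le2s_0e^{-\vartheta t}$ on an interval $[0,t_1]$, then on that interval
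\be\label{tailest}
w(x,t)\le C_*e^{\mu x-\vartheta t}\quad\text{for }x\le0,\qquad\int_0^\infty e^{\mu x}|w(x,t)|\,dx\le C_*e^{-\vartheta t}.
\ee
\end{lemma}

\begin{proof}
By \eqref{size} there is $C_1$, independent of $\vartheta$ and $t_1$, such that
\be\label{C1}
W\le\bar W+C_1e^{-\vartheta t-\kappa|x|}\one,\qquad |w|\le C_1e^{-\vartheta t}.
\ee
Each estimate in \eqref{tailest} remains true when $\mu$ is decreased, so we may treat them separately.

\medskip
\emph{Step 1: a barrier on the left.}
We use an upper bound for $R$ that depends on $w$. The dependence is chosen to cancel the coupling to $Z$, as in the classical Laplace transformation of a hyperbolic equation. With $g_+$ evaluated on the profile, set
\[
\alpha=\frac{g_++\bar R'}{4H}>0,\qquad k=\frac{2U}H-\alpha H+\bar R'+\bar\lambda_+\frac{\alpha'}\alpha .
\]
As $x\to-\infty$,
\[
\alpha H\to\frac{2+F}{2U_L},\qquad k\to\frac{2-F}{2U_L},\qquad (2+F)\bar\lambda_++(2-F)\bar\lambda_-\to4\big(\tfrac32U_L-c\big)>0 .
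\]
Hence there are constants $p,c_0>0$ such that, for all sufficiently large $L$,
\be\label{pchoice}
k\ge c_0,\qquad\bar\lambda_+-kp\ge c_0,\qquad\alpha Hp+\bar\lambda_-\ge c_0\qquad\text{on }x\le-L .
\ee
On $x\le-L$, define
\[
\beta=\beta_0e^{\mu x-\vartheta t}+\beta_1,\qquad r=\alpha(\beta-w),\qquad y=\beta-w+p\beta_x .
\]
Thus $r=\alpha(y-p\beta_x)$. Here $\beta_1>0$ is arbitrary. The other constants are chosen in the order $L,\beta_0,\mu,\vartheta_0$, with $\mu\le\min(\kappa,\kappa',1/L)$.

By \eqref{C1} and the decay of $w(\cdot,0)$, we can take $\beta_0$ so large, independently of $\mu$, that
\be\label{bdry}
y\ge\beta_1,\quad r\ge R-\bar R\quad\text{at }t=0;\qquad y\ge\beta_1,\quad r\ge C_1e^{-\vartheta t}\quad\text{at }x=-L .
\ee
We then take $\mu$ so small that $\beta_x\le\mu\beta_0$ is small, and finally $\vartheta_0/\mu$ small.

Since $y$ is Lipschitz, there is a largest $t_2\in(0,t_1]$ such that $y\ge0$ for $t\le t_2$. On $[0,t_2]$ set $\cZ=\bar Z+C_1e^{-\vartheta t}$ and
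\[
\cR=\bar R+\min(r,C_1e^{-\vartheta t})\ \ \text{for }x\le-L,\qquad \cR=\bar R+C_1e^{-\vartheta t}\ \ \text{for }x\ge-L .
\]
These functions are Lipschitz, by \eqref{bdry}, and are bounded below by a positive constant. The set $\{Z>\cZ\}$ is null, so only \eqref{condR} needs to be checked.

On $\{R>\cR\}$ we have $x<-L$ and $\cR=\bar R+r$. There,
\[
-\alpha p\beta_x\le r\le C_1e^{-\kappa L},\qquad d:=a-A\le C_1e^{-\kappa L}.
\]
So $r$, $y$ and the positive part of $d$ are small, although $d$ may be as negative as $-A$. Up to errors $O(\cE)$, we have $u-U=r-2d$ and $\lambda_+=\bar\lambda_++r-d$. Using \eqref{w},
\[
w_t+\lambda_+w_x=H(u-U)+a(H-h)=Hr-4Hd-F^2d^2(3A+d)+O(\cE).
\]
Concavity of \eqref{concave} in $a$, with the tangent taken at $a=A$, gives
\[
S(h,\cR-2a)\le\bar S-\frac{2U}Hr+g_+d+C|r||d| .
\]
Now combine these with $\bar\lambda_+\bar R'=\bar S$ and $3A+d\ge2A$. The terms linear in $d$ cancel by the choice of $\alpha$, and we find
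\begin{align*}
\cR_t+\lambda_+\cR_x-S(h,\cR-2a)
&\ge kr+\alpha(\beta_t+\bar\lambda_+\beta_x)+2\alpha F^2Ad^2-C(|r|+\beta_x)(|r|+|d|)-C'\cE\\
&\ge\alpha ky+\alpha\Big(\bar\lambda_+-kp-\frac\vartheta\mu\Big)\beta_x-C(y^2+\beta_x^2)-C'\cE .
\end{align*}
The constant $C$ is independent of $L$, $\beta_0$, $\beta_1$ and $\mu$. By \eqref{pchoice} and the smallness of $y$, $\beta_x$ and $\vartheta/\mu$, the right side is at least $-C'\cE$. Lemma \ref{comp} therefore gives $R\le\bar R+r$ for $x\le-L$, $t\le t_2$.

\medskip
\emph{Step 2: the bound on $w$.}
The last inequality says that $u-U\le r-2d$ on the wet set. Hence, on the wet and dry sets alike,
\[
w_t+\bar\lambda_-w_x=h(u-U)+A(h-H)\le hr-F^2d^2(3A+2d)\le hr-F^2Ad^2 .
\]
Since $|h-H|\le C|d|$, it follows that almost everywhere
\[
y_t+\bar\lambda_-y_x+\alpha hy\ge\Big[\alpha Hp+(1+p\mu)\Big(\bar\lambda_--\frac\vartheta\mu\Big)-C\beta_x\Big]\beta_x\ge0 .
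\]
Integrate along the curves $\dot x=\bar\lambda_-(x)<0$, which enter the region through $t=0$ or $x=-L$. By \eqref{bdry} we get $y\ge\beta_1e^{-Ct}>0$ for $t\le t_2$. Thus $t_2=t_1$.

Letting $\beta_1\to0$ gives $w\le(1+p\mu)\beta_0e^{\mu x-\vartheta t}$ for $x\le-L$. With \eqref{C1}, this proves the first estimate in \eqref{tailest}.

\medskip
\emph{Step 3: the right tail.}
Here we use the energy measured in the frame of the equilibrium characteristic. Let $c_R=\frac32U_R<c$ and $\psi(\xi)=\frac12(\xi-c_R)^2$. Then
\[
G_\psi=h(u-c_R)+\Gamma(u),\qquad\Gamma(u)=(c_R-u)u|u| .
\]
The function $\Gamma$ is negative for $u<0$, and $\Gamma'(u)=3u(U_R-u)$ for $u>0$. Its global maximum is therefore at $U_R$. Since $U\ge U_R$,
\[
\Gamma(u)-\Gamma(U)\le3U(U-U_R)\min\big(|u-U|,\,U-U_R\big)\qquad\text{for all }u\in\R .
\]
The right side is at most $Ce^{-\kappa_1x}\varrho$ for $x\ge-1$. This remains true for the averaged source on the dry set. Also, with $v=-w$,
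\[
h(u-c_R)-H(U-c_R)=-v_t+(c-c_R)v_x .
\]
Let $E$ and $\Phi$ be the differences between the values of $\eta_\psi$ and $\Phi_\psi-c\eta_\psi$ on the solution and on the profile. Both are $O(\varrho)$. Subtracting the energy identity of the profile from \eqref{entropy}, we obtain
\be\label{energy}
(E+v)_t+\big(\Phi-(c-c_R)v\big)_x\le Ce^{-\kappa_1x}\varrho\qquad\text{for }x>-1 .
\ee

Let $\chi=e^{\mu x}$ for $x\ge0$, $\chi=(1+x)_+$ for $x\le0$, where $\mu\le\frac12\min(\kappa,\kappa')$. Set
\[
J=\int\chi(E+v)\,dx,\qquad I=\int_0^\infty e^{\mu x}|v|\,dx .
\]
By \eqref{size}, $v\ge-Ce^{-\vartheta t-\kappa x}$ for $x\geq0$. So $\int_0^\infty e^{\mu x}v\,dx=I+O(e^{-\vartheta t})$. By \eqref{size} and integration by parts,
\[
\int_0^\infty e^{\mu x}\varrho\,dx\le C\mu I+Ce^{-\vartheta t}.
\]
Hence $|J-I|\le C\mu I+Ce^{-\vartheta t}$. Testing \eqref{energy} with $\chi$ gives, for small $\mu$,
\[
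J'\le-\mu(c-c_R-C\mu)I+Ce^{-\vartheta t}\le-\tfrac12\mu(c-c_R)J+Ce^{-\vartheta t}.
\]
If $\vartheta_0\le\frac14\mu(c-c_R)$, it follows that $J$, and then $I$, are at most $C_*e^{-\vartheta t}$.
\end{proof}

\subsection{Sliding the barrier}
The next lemma plays the role of a Harnack inequality: it converts a deficit of mass into a pointwise gap.

\begin{lemma}\label{slide}
Given $C_2,\mu>0$, there are $T>0$ and $\gamma\in(0,1)$ with the following property. If, for $t\in[t_0,t_0+T]$,
\be\label{hyp}
w(x,t)\le C_2s(t)e^{\mu x}\quad\text{for }x\le0,\qquad\int_0^\infty e^{\mu x}|w|\,dx\le C_2s(t),
\ee
then $s(t_0+T)\le(1-\gamma)s(t_0)$.
\end{lemma}

\begin{proof}
Take an optimal pair $(\sigma,\eps)$ at a regular time in $[t_0,t_0+1]$, and let $\tilde s\le s(t_0)$ be its value. We may assume $\tilde s>0$. Follow the supersolution \eqref{Bse} for a time between $T_0$ and $T_0+1$, ending at a regular time, and call that time $t=0$. After renaming the parameters, we have
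\[
W\le B:=B_{\sigma,\eps}\quad\text{for }t\geq0,\qquad\sigma+K\eps=\tilde s,\qquad\eps\le Ce^{-\theta T_0}\tilde s .
\]
The constant $T_0$ is chosen last. Thus $\eps/\tilde s$ may be assumed as small as we need, and in particular $\sigma\ge\tilde s/2$.

\medskip
\emph{Step 1: deficit near the front.}
Let
\[
w^\sigma(x,t)=w(x,t)+\int_{-\infty}^x\big(H(y-\sigma)-H(y)\big)\,dy .
\]
Then $w^\sigma_t=j$, and $w^\sigma_x=H(x-\sigma)-h\ge-C\eps e^{-\kappa|x|}$. The integral over the whole line equals $\sigma(H_L-H_R)$.

By \eqref{hyp}, for any $L>1$ we have $w(-L,0)\le C_2\tilde se^{-\mu L}$, and $|w(L',0)|\le C_2\tilde se^{-\mu(L-1)}$ for some $L'\in[L-1,L]$. Since $\sigma\le s_0$, we can therefore fix $L$ and $c_1>0$ such that
\be\label{mass}
w^\sigma(x_2,0)-w^\sigma(x_1,0)\ge c_1\tilde s\qquad\text{whenever }x_1\le-L,\ x_2\ge L .
\ee

\medskip
\emph{Step 2: a gap in depth.}
With $b$ as in Lemma \ref{proflem}, define
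\begin{align*}
\phi_+&=e^{-\Lambda t}\big(w^\sigma(x,t)-w^\sigma(x-bt,0)-C_3\eps t\big)_+,\\
\phi_-&=e^{-\Lambda t}\big(w^\sigma(x+bt,0)-w^\sigma(x,t)-C_3\eps t\big)_+ .
\end{align*}
These functions are Lipschitz and vanish at $t=0$. They and their $x$-derivatives are bounded uniformly in $\Lambda\ge1$ and $C_3\ge0$. Write $B=(\cR_0,\cZ_0)$. We claim that, for suitable large $C_3,\Lambda$ and small $\gamma_0>0$,
\be\label{gap}
R\le\cR_0-\gamma_0\phi_+,\qquad Z\le\cZ_0-\gamma_0\phi_-\qquad\text{on the wet set}.
\ee

For the first bound, apply Lemma \ref{test} to $\hat B=(\cR,\cZ)=(\cR_0-\gamma_0\phi_+,\cZ_0)$. The set $\{Z>\cZ\}$ is null. On $\{R>\cR\}$ the state $(h,u)$ is within $C(\delta+\cE)$ of the apex of $\hat B$. That apex is within $C(\gamma_0\phi_++\eps)$ of $(H,U)(x-\sigma)$. Hence, on this set,
\[
|w^\sigma_t|+|w^\sigma_x|\le C(\delta+\cE+\gamma_0\phi_++\eps).
\]
For small $\gamma_0$ we have $\lambda_{+,\hat B}\ge b$ by \eqref{margin}. Therefore
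\[
(\partial_t+\lambda_{+,\hat B}\partial_x)\big[w^\sigma(x-bt,0)\big]=(\lambda_{+,\hat B}-b)\,w^\sigma_x(x-bt,0)\ge-C\eps .
\]
Choose $C_3$ to absorb the terms in $\eps$. Then
\[
(\partial_t+\lambda_{+,\hat B}\partial_x)\phi_+\le-\Lambda\phi_++C(\delta+\cE+\phi_+)\qquad\text{on }\{R>\cR\}.
\]
Using $\cN_+[B]\ge0$ and \eqref{margin}, we conclude that
\[
\cN_+[\hat B]+(g_++\cR_x)\delta\ge\gamma_0(\Lambda-C)\phi_++(g_0-C\gamma_0)\delta-C\cE .
\]
This gives \eqref{testR} for large $\Lambda$ and small $\gamma_0$. The second bound in \eqref{gap} is proved in the same way, using $(\cR_0,\cZ_0-\gamma_0\phi_-)$ and $\lambda_{-,\hat B}\le-b$.

When the two bounds in \eqref{gap} are added, the unknown value $w^\sigma(x,t)$ drops out:
\be\label{harnack}
4(a_B-a)\ge\gamma_0(\phi_++\phi_-)\ge\gamma_0e^{-\Lambda t}\big(w^\sigma(x+bt,0)-w^\sigma(x-bt,0)-2C_3\eps t\big).
\ee
For small $\gamma_0$ this also holds on the dry set, where $a=0$.

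Let $L_1$ be a constant to be fixed in Step 4, and put $T_1=(L+L_1+1)/b$. By \eqref{mass} and \eqref{harnack}, there is $c_2=c_2(L_1)>0$ such that, if $\eps/\tilde s$ is small enough,
\be\label{depthgap}
a\le a_B-c_2\tilde s\qquad\text{on }\mathcal Q=\{|x|\le L_1+1,\ T_1\le t\le T_1+3\}.
\ee

\medskip
\emph{Step 3: a gap in both invariants.}
Let $0\le\phi\le1$ be a smooth cutoff supported in $\mathcal Q$, equal to $1$ for $|x|\le L_1$, $T_1+1\le t\le T_1+2$. Apply Lemma \ref{test} to $B-c_3\tilde s\phi\one$. Off the support of $\phi$ this is the supersolution $B$. On the support, its residuals are at least $-Cc_3\tilde s$, while $\delta\ge(c_2-c_3)\tilde s$ by \eqref{depthgap}. By \eqref{margin}, the inequalities \eqref{testR} and \eqref{testZ} hold if $c_3>0$ is small. Hence at some regular time $t_*\in[T_1+1,T_1+2]$,
\be\label{fullgap}
W\le B-c_3\tilde s\one\qquad\text{for }|x|\le L_1 .
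\ee

\medskip
\emph{Step 4: the shift.}
Write $X=X(t_*)$, so that $0\leq X\le\tilde s$. For $0<\ell\le1$,
\[
\bar W(x-X)\le\bar W(x-X+\ell)+C_4\ell e^{-\kappa_1|x|}\one .
\]
Take $\ell=c_4\tilde s$, with $C_4c_4\le c_3$ and $c_4s_0\le1$. For $|x|\le L_1$, the error term is covered by \eqref{fullgap}. For $|x|\ge L_1$, it is covered by a small multiple of $\omega$, since $\kappa<\kappa_1$. Thus
\[
W(\cdot,t_*)\le(\bar W+\eps'\omega)(\cdot-X+\ell),\qquad\eps'=C_5\big(\eps+\ell e^{-(\kappa_1-\kappa)L_1}\big),
\]
where $C_5$ does not depend on $L_1$.

Fix $L_1$ so that $KC_5e^{-(\kappa_1-\kappa)L_1}\le\frac12$. This determines $T_1$, $c_2$ and $c_3$. Next take $c_4$ small and $T_0$ large, so that $\eps'\le\eps_0$ and $KC_5\eps\le\ell/4$. Then
\[
s(t_*)\le X-\ell+K\eps'\le\tilde s-\ell/4=(1-c_4/4)\,\tilde s .
\]
The lemma follows, with $\gamma=c_4/4$ and $T=T_0+T_1+5$.
\end{proof}

\subsection{Conclusion of the proof}\label{s:end}

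\begin{proposition}\label{decay}
There is $\vartheta>0$ such that $s(t)\le2s_0e^{-\vartheta t}$ for all $t\ge0$.
\end{proposition}

\begin{proof}
Let $\mu,\vartheta_0,C_*$ be given by Lemma \ref{tails}. Let $T,\gamma$ be given by Lemma \ref{slide} with $C_2=2C_*/s_0$. Choose $\vartheta\in(0,\vartheta_0]$ so small that $\rho:=e^{-\vartheta T}\ge\max(\frac12,1-\gamma)$. We show by induction that $s(nT)\le s_0\rho^n$, which implies the claim.

Suppose this holds for all indices up to $n$. Since $s$ is nonincreasing, $s(t)\le2s_0e^{-\vartheta t}$ on $[0,(n+1)T]$. So \eqref{tailest} holds on that interval.

If $s((n+1)T)>s_0\rho^{n+1}$, then $s(t)\ge\frac12s_0e^{-\vartheta t}$ on $[nT,(n+1)T]$. Thus \eqref{hyp} holds there, and Lemma \ref{slide} gives
\[
s((n+1)T)\le(1-\gamma)s(nT)\le s_0\rho^{n+1},
\]
a contradiction.
\end{proof}

Proposition \ref{decay} and \eqref{size} give both conclusions of Theorem \ref{main} at almost every time after the trapping time. On the bounded interval before that time, they follow from Lemma \ref{apriori} and the weighted bound on $\varrho$. They extend to every $t$, for the weakly continuous representative of $(h,hu)$, by weak lower semicontinuity. This completes the proof of Theorem \ref{main}, and Corollary \ref{maincor} is immediate.

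\appendix
\section{Existence of entropy solutions}\label{s:exist}

We check that the class in Definition \ref{def} is nonempty for all bounded data. The argument is the standard vanishing viscosity method \cite{Di,Che,LPS}. We use the following consequence of the compactness theorem of \cite{LPS}, for adiabatic exponent $2$. Let $(h^n,u^n)$ be bounded in $L^\infty$, with $h^n\ge0$, and suppose that $\partial_t\eta_\psi+\partial_x\Phi_\psi$, evaluated on this sequence, is precompact in $H^{-1}_{loc}$ for every $\psi\in C^2$. Then $(h^n,h^nu^n)$ has a subsequence converging almost everywhere.

\begin{proposition}
For $0<F<2$ and bounded data with $h_0\ge0$, there is an entropy solution of \eqref{sv}.
\end{proposition}

\begin{proof}
Add $\epsilon h_{xx}$ and $\epsilon(hu)_{xx}$ to the right sides of \eqref{sv}. Approximate the data boundedly and almost everywhere by smooth data with $h\ge\epsilon$. For large $H_m$, these lie in the region $\{W\le W_*(H_m)\}$. This region is convex in $(h,hu)$ and is bounded by level curves of the Riemann invariants. By Lemma \ref{faces} the source points into it on both curves. It is therefore invariant \cite{CCS}, and $h$ and $u$ are bounded independently of $\epsilon$. For fixed $\epsilon$, the equation $h_t+(hu)_x=\epsilon h_{xx}$ with bounded $u$ keeps $h$ bounded away from zero on bounded time intervals. Thus the viscous solution is global.

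The viscous solution satisfies
\[
\partial_t\eta_\psi+\partial_x\Phi_\psi=G_\psi+\epsilon\partial_x^2\eta_\psi-\epsilon D_\psi ,
\]
where $D_\psi$ is the Hessian of $\eta_\psi$ in $(h,hu)$, evaluated on $\partial_x(h,hu)$. The term $G_\psi$ is bounded, and $D_\psi\ge0$ for convex $\psi$ \cite{LPT}.

For $\psi=\xi^2/2$ we have $D_\psi=hu_x^2+F^{-2}h_x^2$, so $\epsilon$ times this quantity is bounded in $L^1_{loc}$. For a general $\psi$, both $|D_\psi|$ and $|\partial_x\eta_\psi|^2$ are bounded by a multiple of the same quantity. Murat's lemma \cite{Mu} then gives the required compactness in $H^{-1}_{loc}$.

Along a subsequence, $(h,hu)$ therefore converges almost everywhere, and so does $u$ on the wet set of the limit. On the dry set, let $\nu_{x,t}$ be the Young measure of the approximate velocities. Passing to the limit gives \eqref{entropy}.
\end{proof}

\end{document}
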